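\documentclass[12pt]{amsart}
\usepackage[hmargin=1.1in,vmargin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\re}{Re}
\newcommand{\Cap}{\Cor_{\mathrm{ap}}}

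\title[Binary sequences of every large length]{Binary sequences with an asymptotically optimal correlation for every large length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical families of binary sequences with correlation $O(\sqrt N)$ have lengths $N$ dictated by finite fields, and the known estimates of their aperiodic correlation lose a logarithmic factor. In this paper, we remove both restrictions. For each fixed $k$ and every sufficiently large $N$, we show that there are $N^k$ binary sequences of length $N$ whose periodic and aperiodic correlations are $O(k^2\sqrt N)$. For smaller families we obtain the sharp constant. The Welch bound $(1+o(1))\sqrt N$ on periodic correlation is attained by $\exp(c\sqrt{\log N})$ binary sequences, and the Levenshtein bound $(1+o(1))\sqrt N$ on aperiodic correlation is attained by $\sqrt N/\log^5N$ binary sequences. The main tool, proved here as well, is the existence of polynomials with $v$ coefficients $\pm1$ and modulus at most $(1+\exp(-(\log v)^c))\sqrt v$ on the unit circle.
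\end{abstract}
\maketitle

\section{Introduction}
Code-division multiple access, ranging and synchronization require many binary sequences of a prescribed length $N$ with small autocorrelation and cross-correlation. When the family size tends to infinity, the periodic correlation is at least $(1-o(1))\sqrt N$ by a bound of Welch \cite{We}. Levenshtein \cite{Le} proved the same for the aperiodic correlation. The basic problem of the subject is to decide how closely binary sequences can approach these bounds.

For periodic correlation, there are good answers at special lengths. The Gold sequences \cite{Go} and the small Kasami sets \cite{Ka} have length $2^n-1$, and the latter meet the Welch bound asymptotically. Other families have prime length \cite{Rus} or length $(2^n-1)^2$ \cite{Gon}. Using cyclotomic function fields, Jin, Ma and Xing reached the lengths $q+1$, first for even $q$ \cite{JMX1} and then for odd prime powers $q$ \cite{JMX2}. Their second family has size $q-2$ and correlation at most $4+\lfloor2\sqrt q\rfloor$. Elliptic curves later supplied many more lengths \cite{JMXZ,LZF}. They need a prime power within about $2\sqrt N$ of $N$, and such a prime power is not known to exist for every $N$. As is stressed in \cite{JMX2}, one cannot adjust the length of a good family by inserting or removing entries, and flexible parameters remain a challenge. For $M$ sequences of an arbitrary length, a random choice gives only $O(\sqrt{N\log(MN)})$.

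Much less is known about aperiodic correlation. McEliece \cite{Mc} considered the problem of finding its least order and obtained binary families with correlation $O(\sqrt N\log N)$. Recently, Liu and Liu \cite{LL} proved the bound $O(\sqrt N)$ for the Alltop sequences and for certain Chu sequences, whose alphabets grow with $N$. We know of no published binary family of polynomial size with aperiodic correlation $O(\sqrt N)$, even along a subsequence of lengths.

\subsection{Our main results and techniques}
Write $\Cor(\mS)$ and $\Cap(\mS)$ for the periodic and the aperiodic correlation of a family $\mS$. Our first result gives the optimal order of magnitude for every large length and every polynomial family size.

\begin{theorem}\label{thm:poly}
Fix an integer $k\ge1$. For every sufficiently large $N$, there is a family $\mS$ of $N^k$ binary sequences of length $N$ such that
\[\tfrac12\Cor(\mS)\le\Cap(\mS)\le\big((4k+2)^2+1/\log N\big)\sqrt N.\]
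\end{theorem}

The next two results show that binary sequences attain both lower bounds asymptotically, with no restriction on the length.

\begin{theorem}\label{thm:lev}
For every sufficiently large $N$, there is a family $\mS$ of at least $\sqrt N/\log^5N$ binary sequences of length $N$ such that $\Cap(\mS)\le(1+1/\log N)\sqrt N$.
\end{theorem}

\begin{theorem}\label{thm:welch}
There is a constant $c>0$ such that, for every sufficiently large $N$, some family of at least $\exp(c\sqrt{\log N})$ binary sequences of length $N$ has periodic, odd-periodic and aperiodic correlation at most $(1+2/\log N)\sqrt N$.
\end{theorem}

Table \ref{tab} compares these families with earlier ones.

\begin{table}[ht]
\caption{Parameters of sequence families (P: periodic, A: aperiodic)}\label{tab}
\centering\footnotesize
\begin{tabular}{lllll}
\toprule
Sequence & Length $N$ & Family size & Bound of correlation & Type\\ \midrule
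Gold \cite{Go} & $2^n-1$, $n$ odd & $N+2$ & $1+\sqrt{2N+2}$ & P\\
Kasami \cite{Ka} & $2^n-1$, $n$ even & $\sqrt{N+1}$ & $1+\sqrt{N+1}$ & P\\
Jin, Ma, Xing \cite{JMX2} & $q+1$, $q$ odd & $N-3$ & $4+2\sqrt{N-1}$ & P\\
Elliptic \cite{JMXZ,LZF} & certain $q+1+t$ & $q^{d-1}-1$ & $O(d\sqrt N)$ & P\\
Alltop, non-binary \cite{LL} & prime & $N$ & $O(\sqrt N)$ & P, A\\
Random & any & $N^k$ & $O(\sqrt{kN\log N})$ & P, A\\ \midrule
Theorem \ref{thm:poly} & any large & $N^k$ & $O(k^2\sqrt N)$ & P, A\\
Theorem \ref{thm:lev} & any large & $\sqrt N/\log^5N$ & $(1+o(1))\sqrt N$ & A\\
Theorem \ref{thm:welch} & any large & $\exp(c\sqrt{\log N})$ & $(1+o(1))\sqrt N$ & P, A\\
\bottomrule
\end{tabular}
\end{table}

We start from sparse sequences, with about $\sqrt N$ nonzero entries, whose shifts overlap in very few positions. Convolution with a signed pulse whose Fourier transform has constant modulus would multiply all their correlations by the same number. If the translates of the pulse also tile an interval, then the result is binary. In reality both conditions hold only approximately. We cancel the error by a weak random signal with a prescribed covariance, and then round at random. Since there are polynomially many constraints, the pulse must be flat to within a negative power of $\log N$. The following theorem provides such pulses.

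\begin{theorem}\label{thm:flat}
There is a constant $c>0$ such that, for every sufficiently large $v$, there are $a_0,\dots,a_{v-1}\in\{\pm1\}$ with
\[\max_{|z|=1}\Big|\sum_{n=0}^{v-1}a_nz^n\Big|\le\big(1+\exp(-(\log v)^c)\big)\sqrt v.\]
\end{theorem}

The bound $(1+o(1))\sqrt v$ is a recent theorem of OpenAI \cite{OA1}; see also \cite{OA2}. The proof in \cite{OA1} packs spectra by a hypergraph matching and states no rate, so it does not suffice here. We keep its general plan: build a bounded function of nearly full energy by a recursion, place its components on disjoint sets of frequencies by quadratic phases, and round. Smoothed quadratic phases were used earlier by Bombieri and Bourgain \cite{BB}.

The new ingredient is the packing. We multiply several copies of one function, arrange them in a cycle, and let the spectrum of each copy record which component occurs in the preceding copy. The record is written with Legendre symbols, using Barrington's theorem \cite{Ba} and Kilian's randomization \cite{Ki}. We also borrow Dillon's partial spreads \cite{Di} and the encoding of a branching program by the rank of a matrix \cite{IK}. The sparse sets in Subsection \ref{sub:sets} are of the type familiar from Sidon sets and optical orthogonal codes \cite{Ruz,MZKZ}. Bounding correlation by counting coincidences is also the principle of interleaved constructions such as \cite{Gon}.

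\subsection{Organization of this paper}
Section \ref{sec:2} collects definitions and the results that we quote. Section \ref{sec:3} proves Theorem \ref{thm:flat}. Section \ref{sec:4} deduces the other three theorems, and uses nothing from Section \ref{sec:3} except Theorem \ref{thm:flat}. Section \ref{sec:5} records what remains open.

\section{Preliminaries}\label{sec:2}
Put $e(x)=\exp(2\pi ix)$ and $\T=\R/\Z$. The Fourier transform of a finitely supported function $f$ on $\Z^d$ is $\wh f(\omega)=\sum_nf(n)e(-n\cdot\omega)$, and $|E|$ is the Haar measure of $E\subseteq\T^d$. Intervals of positions are intervals of integers. A sum of sets is \emph{direct} if each of its elements has only one representation.

\subsection{Binary sequences and their correlation}
For finitely supported $f,g:\Z\to\R$, let
\[C_{f,g}(t)=\sum_nf(n)g(n+t),\qquad\text{so that}\qquad \wh{C_{f,g}}=\overline{\wh f}\,\wh g.\]
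A binary sequence of length $N$ is a map $[0,N)\to\{\pm1\}$, extended by zero. Let $\mS=\{\bs_1,\dots,\bs_M\}$ be a family of such sequences and write $C=C_{\bs_\alpha,\bs_\beta}$. At delay $0\le t<N$, the aperiodic, periodic and odd-periodic correlations of $\bs_\alpha$ and $\bs_\beta$ are $C(t)$, $C(t)+C(t-N)$ and $C(t)-C(t-N)$. The case $\alpha=\beta$, $t=0$ is called \emph{trivial}. The largest absolute values of the nontrivial aperiodic and periodic correlations are $\Cap(\mS)$ and $\Cor(\mS)$. Clearly $\Cor(\mS)\le2\Cap(\mS)$. We recall simple forms of the two lower bounds.

\begin{lemma}[\cite{We,Le}]
We have $\Cor(\mS)^2\ge(1-1/M)N$ and $\Cap(\mS)^2\ge(1-2/\sqrt M)N$.
\end{lemma}
\begin{proof}
Suppose that $n$ vectors in $\R^\ell$ have squared norm $N$ and mutual inner products at most $\theta$ in modulus. Their Gram matrix has trace $nN$ and rank at most $\ell$, so $n^2N^2/\ell\le nN^2+n^2\theta^2$. Apply this to all cyclic shifts of the sequences, and then to $\lceil N/\sqrt M\rceil$ consecutive translates of each sequence.
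\end{proof}

\subsection{Positive arrays}
An array $Y=(Y_{\alpha\beta})_{\alpha,\beta\le M}$ of finitely supported real functions on $\Z$ is \emph{positive} if the matrix $(\wh Y_{\alpha\beta}(\omega))$ is Hermitian and positive semidefinite for every $\omega$. The next lemma is the matrix Fej\'er--Riesz theorem \cite{Ro}, with the factor separated into real and imaginary parts.

\begin{lemma}\label{lem:FR}
If $Y$ is positive and supported in $[-n,n]$, then there are real functions $g_{c\alpha}$, $1\le c\le2M$, supported in $[0,n]$, such that $Y_{\alpha\beta}=\sum_cC_{g_{c\alpha},g_{c\beta}}$.
\end{lemma}

\subsection{Concentration and primes}
The two parts below are Bernstein's inequality and a consequence of hypercontractivity \cite[Theorem 9.23]{OD}. The variables may be complex.

\begin{lemma}\label{lem:conc}
For $x\ge1$, each of the following holds with probability at least $1-4\exp(-x)$.
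\begin{itemize}
\item[(a)] A sum of independent centered variables, each of modulus at most $2$ and of total variance $\Sigma$, is $O(\sqrt{x\Sigma}+x)$.
\item[(b)] A polynomial of degree at most two in independent uniform signs, of variance $\Sigma$, differs from its mean by $O(x\sqrt\Sigma)$.
\end{itemize}
\end{lemma}

The supremum of a trigonometric polynomial of degree $n$ is at most twice its maximum on $20n$ equally spaced points. Hence a union bound extends these estimates to suprema. We also use Huxley's theorem \cite{Hu}: for $x^{3/5}\le y\le x/2$, the interval $[x-y,x]$ contains $(1+o(1))y/\log x$ primes.

\subsection{Branching programs}
An \emph{instruction} is a function of a bit string which depends on one bit and takes values in the symmetric group $\mathfrak S_5$. Suppose that a Boolean function $\Psi$ is computed by a circuit of fan-in two and depth $d$. Barrington's theorem \cite{Ba} says that, for any $5$-cycle $\sigma$, the function $\sigma^\Psi$ is a product of at most $4^d$ instructions. The involution $\tau=(1\,3)(2\,4)=(1\,2\,3\,4\,5)^{-1}(1\,4\,3\,2\,5)$ is a product of two $5$-cycles, so we obtain the following.

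\begin{lemma}\label{lem:bar}
For every $T\ge2\cdot4^d$, there are instructions with $\pi_1\cdots\pi_T=\tau^\Psi$.
\end{lemma}

We call this a \emph{program} for $\Psi$. Recall that, on inputs of $s^{O(1)}$ bits, comparison, selection, counting and iterated addition have circuits of depth $O(\log s)$, as does every function of $O(\log s)$ bits.

\section{Binary sequences with a flat spectrum}\label{sec:3}
In this section we prove Theorem \ref{thm:flat}. The notation is local to the section. Let $s$ be a large integer and put
\[\eps=2^{-s},\qquad J=s^4,\qquad h=1000s.\]
A map between strings of $s^{O(1)}$ bits is \emph{easy} if, on its domain, each output bit is computed by a circuit of fan-in two and depth $O(\log s)$.

\subsection{Flat functions and bounded systems}
We call a finitely supported $f:\Z^d\to\mathbb C$ \emph{flat on $E$ with mass $\mu$} if $\|f\|_2^2\ge(1-\eps s^{O(1)})\mu$ and, almost everywhere,
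\[|\wh f|\le(1+\eps s^{O(1)})\sqrt{\mu/|E|}\,\one_E+\exp(s^{O(1)}-1/\eps).\]
The ratio $\mu/|E|$ is the \emph{density}. All masses, measures and numbers of terms below lie between $\exp(-s^{O(1)})$ and $\exp(s^{O(1)})$. Thus the additive error keeps its form under our operations, and $\|f\|_2^2/\mu$ is within $\eps s^{O(1)}$ of $1$. The following rules come directly from the definition and Parseval's identity. We disregard null sets.
\begin{itemize}
\item[(F1)] A tensor product of $s^{O(1)}$ flat functions is flat on the product of the sets, and the masses multiply.
\item[(F2)] A sum of functions that are flat on disjoint sets with the same density is flat on the union, and the masses add. In particular, if $E$ and $-E$ are disjoint, then $\re f$ is flat on $E\cup(-E)$ with mass $\mu/2$.
\item[(F3)] Let $g(n)=\sum_{\beta\in H}g_\beta e(\beta\cdot n)$, where $|g_\beta|^2\le(1+\eps)/|H|$ and $\sum|g_\beta|^2\ge1-\eps$. If the sets $E+\beta$, $\beta\in H$, are disjoint, then $fg$ is flat on $E+H$ with mass $\mu$.
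\end{itemize}

For $\re z>0$, let $g_z(x)=z^{-1/2}\exp(-\pi x^2/z)$. Put $I=[\eps,1-\eps]$ and $w=\one_I*g_{\eps^4}$.

\begin{lemma}\label{lem:chirp}
Let $0<\Omega\le1$, and let $\ell\le\exp(s^{O(1)})$ be an integer with $\ell\Omega\ge\eps^{-5}$. Then
\[\psi(n)=w(n/\ell)\,e\big(\beta n+\Omega n^2/(2\ell)\big)\,\one_{[0,\ell)}(n)\]
is flat on $[\beta,\beta+\Omega)$ with mass $\ell$. Moreover, $|\psi|\le1$, and consecutive values of $\psi$ on $[0,\ell)$ differ by $O(|\beta|+\Omega)$.
\end{lemma}
\begin{proof}
The last sentence follows from $0\le w\le1$ and $|w'|\le\eps^{-2}$. For the rest, take $\beta=0$. Put $A=\ell\Omega$ and $\phi(x)=w(x)e(Ax^2/2)$. On $\R$, the Fourier transforms of $g_z$ and $e(Ax^2/2)$ are $\exp(-\pi zy^2)$ and $A^{-1/2}e(1/8-y^2/(2A))$. Therefore
\[|\wh\phi(y)|=A^{-1/2}\,|(\one_I*g_z)(y/A)|,\qquad z=\eps^4+i/A.\]
We have $|g_z|=(|z|/\eps^4)^{1/2}g_{z'}\le(1+\eps)g_{z'}$, where $z'=|z|^2/\eps^4\le2\eps^4$. Poisson summation gives
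\[\Big|\sum_{n\in\Z}\phi(n/\ell)e(-n\omega)\Big|\le(1+\eps)\sqrt{\ell/\Omega}\,\sum_{u\in\Z}(\one_I*g_{z'})\Big(\frac{\omega+u}\Omega\Big).\]
The function $\one_I*g_{z'}$ is at most $1$, and at most $\exp(-\delta^2\eps^{-4})$ at distance $\delta$ from $I$. Hence the last sum is at most $\one_{[0,\Omega)}(\omega)+O(\exp(-\eps^{-2}))$. By the same tail bound, the terms with $n\notin[0,\ell)$ contribute $O(\ell\exp(-\eps^{-2}))$ on the left, and $w\ge1-\eps$ on $[2\eps,1-2\eps]$. Thus $\|\psi\|_2^2\ge(1-O(\eps))\ell$.
\end{proof}

Given a square of positions and a rectangle $R$ of frequencies, we write $\psi_R$ for the tensor product of the two corresponding functions, translated to that square.

A system $(G_\gamma)_{\gamma\in S}$ of real functions, indexed by a set $S\subseteq\F_2^\nu$, is \emph{bounded} if $|\sum_\gamma G_\gamma(n)(-1)^{\gamma\cdot z}|\le1$ for all $n$ and $z$. Walsh coefficients are normalized as averages. We need three observations.
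\begin{itemize}
\item[(B1)] If $(G_\gamma)$ is bounded and $\phi(\gamma;n,y)\in\F_2$ is affine in $\gamma$, then the Walsh coefficients in $(z,y)$ of $\sum_\gamma G_\gamma(n)(-1)^{\gamma\cdot z+\phi}$ form a bounded system.
\item[(B2)] If $(G_\gamma)$ is bounded and each $b_t(\gamma)\in[-1,1]$ depends on one bit of $\gamma$, then $|\sum_\gamma G_\gamma\prod_tb_t(\gamma)|\le1$. Indeed, $b_t$ is a convex combination of $\pm1$ and $\pm(-1)^{\gamma_i}$ for some $i$.
\item[(B3)] For a square matrix $M$ of rank $r$ over $\F_2$, the Walsh coefficients in $(y,y')$ of $(-1)^{y'\cdot My}$ equal $\pm2^{-r}$ on $\im M^{\mathsf T}\times\im M$ and vanish elsewhere.
\end{itemize}

\subsection{A bounded function of nearly full energy}
For $1\le j\le J$, let $m_j$ be the $(4Jj)$-th prime and let $q_j=2^{m_j}-1$. The $q_j$ are coprime to one another and to $3$. Put $\Pi=q_1\cdots q_J$. We shall choose two integers $P$ and $L$ at the end of the proof. Until then we assume only that
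\begin{equation}\label{eq:PL}
P\le\exp(s^{O(1)}),\quad\gcd(P,3\Pi)=1,\quad 27\cdot2^{m_J}\mid L,\quad 1\le\frac{L}{4^JP\Pi}\le8.
\end{equation}
Put $\ell_j=L/(9\cdot2^{m_j})$ and $\Omega_j=q_j/(2P\Pi)$. As $m_j-m_{j-1}\ge4J$, we have
\begin{equation}\label{eq:scale}
\ell_j\Omega_j\asymp4^J,\qquad\ell_j\Omega_{j-1}=O(4^{-J}).
\end{equation}
Define subsets of $\T^2$ by
\[E_0=[-\Omega_1,\Omega_1)^2,\qquad E_j=\{\omega:3\omega\in[-\Omega_j,\Omega_j)^2\}\quad(1\le j\le J).\]

For each $j$, divide $[0,L)^2$ into squares of side $\ell_j$. For $j=1$, these squares are the \emph{cells of level $1$}. For $j\ge2$, a \emph{cell of level $j$} is the intersection of such a square with a coset of $3\Z^2$. Each cell lies in one cell of every lower level.

Write the elements of $X=\F_2^6\times\F_2^J$ as $\xi=(\xi_0,\xi_1,\dots,\xi_J)$. The \emph{level} of $\xi$ is the largest $j\ge1$ with $\xi_j=1$; only those $\xi$ that have a level will occur as Walsh frequencies. The \emph{class} of $\xi$ is its level, except that $\xi$ has class $0$ if it has level $1$ and $\xi_0=0$.

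\begin{prop}\label{prop:mart}
There are a bounded system $(c_\xi)$ on $[0,L)^2$, sets $\mQ_j$ of cells of level $j$, and integers $J\le k_j\le2m_J$ with the following properties.
\begin{itemize}
\item[(i)] If $\xi$ has level $j$ and class $j'$, then $c_\xi$ vanishes outside the cells in $\mQ_j$. For each $Q\in\mQ_j$, the function $c_\xi\one_Q$ is flat on $E_{j'}$ with mass $4^{-k_j}L^2/2$.
\item[(ii)] The sum of all these masses lies between $(1-3\sqrt\eps)L^2$ and $(1-\sqrt\eps)L^2$. The sum over class $1$ exceeds $9L^2/16$.
\end{itemize}
\end{prop}
\begin{proof}
Put $\rho=1-\sqrt\eps$. We construct functions $F_j(x,n)\in[-\rho,\rho]$, where $F_j$ depends on $x\in X$ only through $x_0,\dots,x_j$. The $c_\xi$ will be the Walsh coefficients of $F_J$.

\emph{The first level.} Identify $\F_2^6$ with the plane $\F_8^2$. Let $\zeta$ vanish at the origin and be constant on each of the nine punctured lines through it, taking each cube root of unity on three lines. A nontrivial additive character is trivial on exactly one line. So the Walsh coefficients of $\zeta$ have modulus $1/8$, except the one at zero, which vanishes.

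Let $R=[0,\Omega_1)\times[-\Omega_1,\Omega_1)$. On each cell of level $1$, define
\[\phi(n)=\psi_{R/3}(n)\,e\Big(\frac{n_1^2+n_2^2}3\Big),\qquad F_1=\frac98(-1)^{x_1}\re\Big(\zeta(x_0)\phi-\frac18\psi_R\Big).\]
The function $\psi_R$ has the same modulus as $\phi$ and three times its argument. Since $\max|\cos\theta-\frac18\cos3\theta|=(11/12)^{3/2}$, we get $|F_1|<0.99$. By Lemma \ref{lem:chirp}, (F2) and (F3), the $64$ Walsh coefficients of $F_1$ satisfy (i), with mass $\frac12(9/64)^2\ell_1^2$ on each cell. Thus $k_1=m_1+6$, and class $1$ has total mass $\frac{63}2(9/64)^2L^2>9L^2/16$.

\emph{The later levels.} Let $j\ge2$. Put $\varphi(y)=\sqrt{\rho^2-y^2}$, and let $\Phi$ be the mean of $\varphi(F_{j-1})$ over $x$ and $n$. If $\Phi\le4\eps$, set $F_j=F_{j-1}$, $\mQ_j=\emptyset$ and $k_j=J$.

Otherwise, consider the pairs $(x,Q)$, where $x=(x_0,\dots,x_{j-1})\in\F_2^{j+5}$ and $Q$ is a cell of level $j$. By Lemma \ref{lem:chirp} and \eqref{eq:scale}, $F_{j-1}(x,\cdot)$ varies by $O(4^{-J})\le\eps^2$ on $Q$. Let $\delta$ be the minimum of $\rho-|F_{j-1}(x,\cdot)|$ on $Q$. Pairs with $\delta<\eps^2$ contribute at most $2\eps$ to $\Phi$. Give every other pair a type $(t,r)$ as follows: $2^{-t}\le\delta<2^{1-t}$, and the number of pairs with this $Q$ and this $t$ lies in $[2^r,2^{r+1})$. Then $1\le t\le2s$. Types with $2^r<\eps^22^{j+5}$ contribute at most $4s\eps^2\le\eps$. Only $O(s^2)$ types remain, so one of them contributes $\gg\Phi/s^2$.

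Fix this type, let $\mQ_j$ be the set of cells in which it occurs, and select exactly $2^r$ pairs of this type for each such cell. On these pairs $\varphi(F_{j-1})\le3\cdot2^{-t/2}$. Hence the proportion $\theta$ of selected pairs satisfies $\theta2^{-t/2}\gg\Phi/s^2$.

Choose $a\in[2^{-t-1},2^{-t}]$ such that
\begin{equation}\label{eq:kj}
4^{-j-5}\,2^r a^2(\ell_j/3)^2=4^{-k_j}L^2
\end{equation}
for an integer $k_j$. Then $m_j\le k_j\le2m_J$. Let $Q\in\mQ_j$ be the set $n^0+3\cdot[0,\ell_j/3)^2$. For its $i$-th selected pair $(x,Q)$, where $0\le i<2^r$, put
\[d(x,n^0+3n)=a\re\psi_{R_i}(n),\qquad R_i=\big[i2^{-r}\Omega_j,(i+1)2^{-r}\Omega_j\big)\times[-\Omega_j,\Omega_j).\]
Let $d=0$ on all other pairs, and set $F_j=F_{j-1}+(-1)^{x_j}d$. Then $|F_j|\le\rho$, and the new Walsh coefficients have level $j$. Lemma \ref{lem:chirp} applies because $2^{-r}\ell_j\Omega_j\gg2^J$. The $2^r$ nonzero functions $d(x,\cdot)\one_Q$ are flat, each with mass $a^2|Q|/2$, on sets of equal measure that partition $E_j$. Now (F2) and \eqref{eq:kj} give (i).

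On a selected pair, $-\varphi''=\rho^2\varphi^{-3}\gg2^{3t/2}$ between $F_{j-1}-d$ and $F_{j-1}+d$. So the mean of $\varphi$ decreases by $\gg\theta a^22^{3t/2}\gg\Phi/s^2$. As $J=s^4$, the mean of $\varphi(F_J)$ is at most $4\eps$. The mean of $F_J^2$ therefore lies in $[\rho^2-4\eps,\rho^2]$, and Parseval's identity gives (ii).
\end{proof}

\subsection{Equalizing the components}
Next we give all components the same mass, and spread each over a fundamental domain of the group $H_P=P^{-1}\Z^2/\Z^2$. In this subsection and the next, the lengths of all bit strings and the bounds on all circuit depths depend only on $s$. Put $k=6Jm_J+1$.

\begin{prop}\label{prop:equal}
There are a bounded system $(A_\gamma)_{\gamma\in S}$ on $[0,L)^2$, a partition of $S$ into classes $S_0,\dots,S_J$, and fundamental domains $E_0^*,\dots,E_J^*$ for $H_P$ in $\T^2$, with the following properties.
\begin{itemize}
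\item[(i)] For $\gamma\in S_j$, the function $A_\gamma$ is flat on $E_j^*$ with mass $2^{-k}L^2$. Moreover, $|S|\ge(1-3\sqrt\eps)2^k$.
\item[(ii)] There is an easy injection $\num:S\to\{0,1\}^k$ whose first $2s$ bits determine the class. If its first four bits represent an integer $b(\gamma)\le8$, then $\gamma\in S_1$.
\end{itemize}
\end{prop}
\begin{proof}
For $1\le i\le J$, the affine map $\lambda_i(\xi)=(\xi_i+1,\xi_{i+1},\dots,\xi_J)$ vanishes exactly when $\xi$ has level $i$. By linear embeddings, we regard its value as an element of $\F_{2^{k_i}}$ and also of $\F_{2^{m_i}}$. Put $\lambda_0=1$, and define $k_0$ by $k_0+\dots+k_J=3Jm_J$. Let $\alpha_i$ generate $\F_{2^{m_i}}^*$. Number the cells in $\mQ_i$ consecutively from $0$. Let $\iota_i(n)\in\F_2^{3m_J}$ be the binary number of the cell in $\mQ_i$ containing $n$, or zero if there is none. Consider
\begin{equation}\label{eq:A}
\sum_\xi c_\xi(n)\,\chi_\xi(n)\,(-1)^{\xi\cdot x+\sum_{i\ge1}\xi_i\iota_i(n)\cdot u_i+\sum_{i\ge0}\Tr(\lambda_i(\xi)y_iy_i')},
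\end{equation}
where $u_i\in\F_2^{3m_J}$, $y_i,y_i'\in\F_{2^{k_i}}$, all traces are to $\F_2$, and
\[\chi_\xi(n)=\prod_{i=1}^J(-1)^{\Tr(\lambda_i(\xi)(\alpha_i^{n_1}+\alpha_i^{n_2}))}.\]
Let the $A_\gamma$ be the nonzero Walsh coefficients of \eqref{eq:A} in $(x,u,y,y')$. They form a bounded system by (B1).

Let $\xi$ have level $j$ and class $j'$, and let $Q\in\mQ_j$. The $u$-frequency $(\xi_i\iota_i(n))_i$ is constant on $Q$ and identifies $Q$. The form $\Tr(\lambda_i(\xi)y_iy_i')$ is zero for $i=j$ and nondegenerate otherwise. By (B3), the indices $\gamma$ correspond to triples $(\xi,Q,\kappa)$, where $\kappa$ is an arbitrary string of $2\sum_{i\ne j}k_i$ bits, and
\[A_\gamma=\pm2^{-\sum_{i\ne j}k_i}\,c_\xi\one_Q\,\chi_\xi.\]
Give $\gamma$ the class of $\xi$.

By the evaluation of Gauss sums, the Fourier coefficients of an $m$-sequence of period $q_i$ have modulus at most $\sqrt{q_i+1}/q_i$. So $\chi_\xi$ satisfies the conditions of (F3) with $H=(q_j/\Pi)\Z^2/\Z^2$. Since $3\nmid P\Pi$, the set $E_{j'}$ is a fundamental domain for $(q_j/(P\Pi))\Z^2/\Z^2=H\oplus H_P$. Thus $A_\gamma$ is flat with mass $2^{-k}L^2$ on $E_{j'}^*=E_{j'}+H$, a fundamental domain for $H_P$. The total mass of each class is unchanged. This proves (i), and shows that $|S|\le(1-\sqrt\eps)2^k$ and $|S_1|>\frac9{16}2^k$.

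To prove (ii), first map $S_j$ bijectively onto $[0,|S_j|)$ by concatenating binary digits. For $j\ge2$ use $(\iota_j(Q),\xi_0,\dots,\xi_{j-1},\kappa)$. For $j=0$ use $(\iota_1(Q),\kappa)$. For $j=1$ use $(63\iota_1(Q)+\xi_0-1,\kappa)$, reading $\xi_0$ as an integer. Then translate these intervals to disjoint intervals in $[0,2^k)$ that start at multiples of $2^{k-2s}$, with the interval for $S_1$ starting at $0$. There is room because $(J+1)2^{-2s}\le\sqrt\eps$. The resulting map involves only selection and addition, so it is easy.
\end{proof}

\subsection{A cycle of components}
We now multiply $h$ copies of this system, indexed by $i\in\Z/h\Z$. In most products, more than half of the factors have class $1$. Any two such products have the same class in some position, and this will separate their spectra. The other products will be split into terms of very small mass.

\begin{prop}\label{prop:cycle}
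There is a bounded system $(G_\Gamma)$ on $[0,L)^{2h}$ whose indices are divided into good and bad ones, together with easy maps $\Gamma\mapsto\Psi_i(\Gamma)\in\{0,1\}^{K_i}$, such that the following hold with $K=K_1+\dots+K_h$.
\begin{itemize}
\item[(i)] Each $G_\Gamma$ is a scalar multiple of some $A_{\gamma_1}\otimes\dots\otimes A_{\gamma_h}$. Its mass is $2^{-K}L^{2h}$ if $\Gamma$ is good, and $\eps^42^{-K}L^{2h}$ if $\Gamma$ is bad. At least $(1-4h\sqrt\eps)2^K$ indices are good.
\item[(ii)] Let $j_i(\Gamma)$ be the class of $\gamma_i$. Call $\Gamma,\Gamma'$ compatible if $\Psi_i(\Gamma)=\Psi_i(\Gamma')$ for every $i$ with $j_i(\Gamma)=j_i(\Gamma')$. Then compatible good indices are equal, and compatible bad indices with the same $j_1$ are equal.
\end{itemize}
\end{prop}
\begin{proof}
Call $\gamma=(\gamma_1,\dots,\gamma_h)\in S^h$ good if $b(\gamma_i)\le8$ for more than $h/2$ values of $i$, and bad otherwise. By Hoeffding's inequality, the proportion of bad vectors $(b_1,\dots,b_h)$ in $[0,16)^h$ is at most $\exp(-h/128)\le2^{-10s}$. Hence at least $(1-4h\sqrt\eps)2^{hk}$ tuples $\gamma$ are good.

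Badness is an easy predicate. Take a program $\pi_1,\dots,\pi_T$ for it, with $T=s^{O(1)}$, and let $\mathfrak S_5$ permute the coordinates of $\F_2^5$. Define a linear map on $(\F_2^5)^T$ by
\[(M_\gamma y)_t=y_{t-1}+\pi_t(\gamma)y_t\qquad(t\in\Z/T\Z).\]
It is affine in $\gamma$. Its kernel is isomorphic to the fixed space of $\pi_1\cdots\pi_T$, which has dimension $5$ if $\gamma$ is good and $3$ if $\gamma$ is bad. A vector in the kernel of $M_\gamma$ or $M_\gamma^{\mathsf T}$ is determined by its last block. So, for good $\gamma$, both kernels project onto the last block. Taking orthogonal complements, we see that a vector in $\im M_\gamma$ or $\im M_\gamma^{\mathsf T}$ is then determined by its first $T-1$ blocks.

Apply (B1) to the bounded system $(A_{\gamma_1}\otimes\dots\otimes A_{\gamma_h})$, taking for $\phi$ the sum of $s$ copies of $y'\cdot M_\gamma y$ in independent variables. Call the nonzero coefficients $G_\Gamma$, where $\Gamma=(\gamma,\vartheta)$ and $\vartheta$ has $10sT$ bits. The index $\Gamma$ is good if $\gamma$ is. By (B3),
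\[G_\Gamma=\pm2^{-5s(T-1)}A_{\gamma_1}\otimes\dots\otimes A_{\gamma_h}\]
for good $\gamma$, and there is an extra factor $\eps^2$ for bad $\gamma$. For each good $\gamma$ there are $2^{10s(T-1)}$ values of $\vartheta$, and they are determined by a fixed set of $10s(T-1)$ coordinates, which we denote by $\vartheta'$. This proves (i) with $K_1=k+10s(T-1)$ and $K_i=k$ for $i\ne1$.

For good $\Gamma$, put
\[\Psi_1=(\num(\gamma_h),\vartheta'),\qquad\Psi_i=\num(\gamma_{i-1})\quad(i\ne1).\]
Two good indices have a common position $i$ of class $1$. If they are compatible, then they have the same $\Psi_i$, hence the same $\gamma_{i-1}$, and hence the same class in position $i-1$. Going around the cycle shows that they are equal.

For bad $\Gamma$, first write the position of $(b(\gamma_i))_i$ in the lexicographic list of bad vectors, using $4h-10s$ bits. Append bits $5,\dots,2s$ of every $\num(\gamma_i)$, then their remaining bits, and then $\vartheta$. This string has $K$ bits and determines $\Gamma$. Cut it into consecutive pieces $\Psi_1,\dots,\Psi_h$ of lengths $K_1,\dots,K_h$. Since $K_1\ge2sh$, the piece $\Psi_1$ determines all the classes. So two compatible bad indices with the same $j_1$ have the same classes, hence the same pieces, and are equal.

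Finally, the lexicographic position is a sum of $h$ integers. The $i$-th summand depends only on $b(\gamma_i)$ and on the number of $i'<i$ with $b(\gamma_{i'})\le8$. Thus all the maps $\Psi_i$ are easy.
\end{proof}

\subsection{Separating the spectra}
It remains to write $\Psi_i(\Gamma)$ into the spectrum of the $i$-th factor, using only the multipliers allowed by (B2).

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $s=\lfloor(\log v)^{1/C}\rfloor$ for a large absolute constant $C$. For each $i$, take a program for each bit of $\Psi_i$. By Lemma \ref{lem:bar}, we may assume that these $K_i$ programs have $U=s^{O(1)}$ instructions in total, where $U$ depends only on $s$.

\emph{Choice of $P$ and $L$.} Let $p_1,\dots,p_{U-1}$ be the first primes above $\Pi$, and let $p_U$ be a larger prime. Put
\[P=\prod_tp_t,\qquad P'=\prod_t120\lfloor p_t/120\rfloor\ge(1-\eps)P,\qquad L_*=(2^Kv)^{1/(2h)}P'^{-1/2}.\]
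For large $C$, the ratio $L_*/(4^JP\Pi)$ exceeds $2$ at the smallest choice of $p_U$. It tends to zero as $p_U$ grows, and drops by a factor of at most $4$ from one prime to the next. Choose $p_U$ so that it lies in $[2,8]$, and round $L_*$ down to a multiple $L$ of $27\cdot2^{m_J}$. Then \eqref{eq:PL} holds, and $V=2^{-K}L^{2h}P'^h$ lies in $[(1-\eps)v,v]$.

\emph{Labels.} Fix $B\subset\mathfrak S_5$ with $\mathfrak S_5=B\sqcup\tau B$. For a program $\pi_1,\dots,\pi_T$, let $g_0=1$, choose $g_1,\dots,g_{T-1}\in\mathfrak S_5$ and $g_T\in B$, and define labels $\sigma_t=g_{t-1}^{-1}\pi_t(\Gamma)g_t$. There are $120^T/2$ choices. The labels determine the output bit, because their product lies in $B$ or $\tau B$ accordingly. Together with $\Gamma$, they determine the $g_t$.

A \emph{key} $r$ for position $i$ consists of such a choice for each of the $K_i$ programs, and of integers $0\le w_t<\lfloor p_t/120\rfloor$ for $1\le t\le U$. There are $2^{-K_i}P'$ keys, and we identify them with an interval of integers. Number the resulting labels $\sigma_1,\dots,\sigma_U$. For each $t$, fix pairwise non-proportional nonzero linear forms $\Lambda_{t,\sigma,w}$ on $\F_{p_t}^2$, indexed by $\sigma\in\mathfrak S_5$ and $0\le w<\lfloor p_t/120\rfloor$. Define a product of Legendre symbols
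\[u_{i,\Gamma,r}(n)=\prod_{t=1}^U\left(\frac{\Lambda_{t,\sigma_t,w_t}(n)}{p_t}\right),\qquad n\in\Z^2.\]
Let $H_i(\Gamma,r)$ consist of the points of $H_P=\bigoplus_tp_t^{-1}\Z^2/\Z^2$ whose $t$-th component is a nonzero multiple of $p_t^{-1}\Lambda_{t,\sigma_t,w_t}$ for every $t$. The Fourier coefficients of $u_{i,\Gamma,r}$ have modulus $P^{-1/2}$ on this set and vanish elsewhere. The set has $\prod(p_t-1)\ge(1-\eps)P$ points. Each of them determines all $\sigma_t$ and $w_t$. So it determines $\Psi_i(\Gamma)$, and together with $\Gamma$ it determines $r$.

\emph{The array.} For $n_i\in[0,L)^2$ and keys $r_i$, put
\[f(n_1,\dots,n_h,r_1,\dots,r_h)=\sum_\Gamma G_\Gamma(n_1,\dots,n_h)\prod_{i=1}^hu_{i,\Gamma,r_i}(n_i).\]
This is a function on a box of $V$ points in $\Z^{3h}$. Each label depends on one bit of $\Gamma$, so $|f|\le1$ by (B2).

Write $f=\sum f_{\Gamma,r}$, where $f_{\Gamma,r}$ is the term $\Gamma$ restricted to a single value of $r=(r_1,\dots,r_h)$. By (F1) and (F3), $f_{\Gamma,r}$ is flat, with the mass of $G_\Gamma$, on
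\[\prod_{i=1}^h\big(E^*_{j_i(\Gamma)}+H_i(\Gamma,r_i)\big)\times\T^h.\]
All these sets have the same measure $(1+O(h\eps))P^{-h}$. Hence the good terms have a common density $(1+O(h\eps))V$, and the bad terms have $\eps^4$ times that density.

Suppose that the sets for $(\Gamma,r)$ and $(\Gamma',r')$ meet. If $j_i(\Gamma)=j_i(\Gamma')$, then $H_i(\Gamma,r_i)$ meets $H_i(\Gamma',r_i')$, since each $E_j^*$ is a fundamental domain for $H_P$. Thus $\Gamma$ and $\Gamma'$ are compatible, and $\Gamma=\Gamma'$ forces $r=r'$. By Proposition \ref{prop:cycle}, the sets of the good terms are disjoint, and each frequency lies in the sets of at most $J+1$ bad terms. By (F2), the sum of the good terms is flat with mass at least $(1-4h\sqrt\eps)V$. The Fourier transform of the sum of the bad terms is $O(J\eps^2\sqrt V)$. Therefore
\[\|\wh f\|_\infty\le(1+\eps s^{O(1)})\sqrt V,\qquad\|f\|_2^2\ge(1-5h\sqrt\eps)V.\]

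\emph{Rounding.} List the entries of $f$ in lexicographic order and append $v-V$ zeros. This restricts $\wh f$ to a circle in $\T^{3h}$, so its supremum does not increase. Choose independent signs $a_n$ whose means are the listed entries. Their total variance is $O(h\sqrt\eps\,v)$. By Lemma \ref{lem:conc}(a), for some choice the Fourier transform changes everywhere by $O\big((h\sqrt\eps\,v\log v)^{1/2}+\log v\big)$. Since $\log v=s^{O(1)}$, we obtain $\|\wh a\|_\infty\le(1+\eps^{1/5})\sqrt v$. This proves the theorem with $c=1/(2C)$.
\end{proof}

\section{Binary sequences with a low correlation of every large length}\label{sec:4}
Throughout this section, $N$ is sufficiently large and $\eta=(\log N)^{-4}$. Implied constants may depend on the fixed integer $k$.

\subsection{From sparse sequences to binary sequences}
A \emph{pulse} is a function $a:\Z\to\{0,\pm1\}$ whose support $T$ has finite size $v$ and which satisfies
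\[\|\wh a\|_\infty^2\le v':=(1+\eta^4)v.\]
By Theorem \ref{thm:flat}, every arithmetic progression with at least $\exp(\frac12\sqrt{\log N})$ terms is the support of a pulse. The same holds for a direct sum of at most $\log N$ such progressions. Indeed, we may convolve the corresponding sequences, and the relative error in Theorem \ref{thm:flat} is smaller than every fixed power of $1/\log N$.

\begin{prop}\label{prop:transfer}
Let $a$ be a pulse with support $T$ of size $v$, and let $M\le N^k$. Let $b_1,\dots,b_M:\Z\to\{0,\pm1\}$ have supports $D_\alpha$. Assume that each sum $D_\alpha+T$ is direct, lies in $[0,(1-\eta)N)$, and has $(1-O(\eta))N$ elements. Let $Z$ be a positive array supported in $|t|<(1-\eta)N$ such that
\[Z_{\alpha\alpha}(0)=O(\eta^4N/v),\qquad|\wh b_\alpha|^2+\wh Z_{\alpha\alpha}=O\big((N/v)\log^2N\big).\]
Then there are binary sequences $\bs_1,\dots,\bs_M$ of length $N$ such that, in all nontrivial cases,
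\[|C_{\bs_\alpha,\bs_\beta}(t)|\le v\,|C_{b_\alpha,b_\beta}(t)+Z_{\alpha\beta}(t)|+\sqrt N/\log N\qquad(t\in\Z).\]
\end{prop}
\begin{proof}
The function $f_\alpha=a*b_\alpha$ equals $\pm1$ on $D_\alpha+T$ and vanishes elsewhere. Put
\[Y_{\alpha\beta}=v'(C_{b_\alpha,b_\beta}+Z_{\alpha\beta})-C_{f_\alpha,f_\beta}.\]
Then $\wh Y_{\alpha\beta}=(v'-|\wh a|^2)\overline{\wh b_\alpha}\,\wh b_\beta+v'\wh Z_{\alpha\beta}$, so $Y$ is positive. It is supported in $|t|<(1-\eta)N$, and
\begin{equation}\label{eq:Y}
\int_\T\wh Y_{\alpha\alpha}=Y_{\alpha\alpha}(0)=O(\eta^4N),\qquad|\wh f_\alpha|^2+\wh Y_{\alpha\alpha}=O(N\log^2N).
\end{equation}
Take $g_{c\alpha}$ from Lemma \ref{lem:FR}. Let $L=\lfloor\eta N\rfloor$, choose independent uniform signs $\zeta_{c,u}$, and define
\[G_\alpha(n)=L^{-1/2}\sum_c\sum_{u=0}^{L-1}\zeta_{c,u}\,g_{c\alpha}(n-u).\]
This function is supported in $[0,N)$, and the mean of $C_{G_\alpha,G_\beta}$ is $Y_{\alpha\beta}$. By Parseval's identity, the variances of $G_\alpha(n)$, $C_{G_\alpha,f_\beta}(t)$ and $C_{G_\alpha,G_\beta}(t)$ are at most
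\[\frac1L\int_\T\wh Y_{\alpha\alpha},\qquad\frac1L\int_\T\wh Y_{\alpha\alpha}|\wh f_\beta|^2,\qquad\frac2L\int_\T\wh Y_{\alpha\alpha}\wh Y_{\beta\beta}.\]
By \eqref{eq:Y}, the first is $O(\eta^3)$ and the others are $O(\eta^3N\log^2N)$. There are $N^{O(1)}$ such variables. Lemma \ref{lem:conc}(b) gives a choice of signs for which $|G_\alpha|\le\eta$ and
\begin{equation}\label{eq:fG}
C_{f_\alpha+G_\alpha,f_\beta+G_\beta}=v'(C_{b_\alpha,b_\beta}+Z_{\alpha\beta})+O(\eta\sqrt N)
\end{equation}
everywhere, for all $\alpha$ and $\beta$.

Put $y_\alpha=(f_\alpha+G_\alpha)/(1+\eta)$. Then $|y_\alpha|\le1$ and $\sum_{0\le n<N}(1-y_\alpha(n)^2)=O(\eta N)$. Choose independent signs $\bs_\alpha(n)$ with means $y_\alpha(n)$. In a nontrivial correlation, the term $\bs_\alpha(n)\bs_\beta(n+t)$ has mean $y_\alpha(n)y_\beta(n+t)$ and variance at most $2-y_\alpha(n)^2-y_\beta(n+t)^2$. These terms are independent if $\alpha\ne\beta$. If $\alpha=\beta$, they are independent within each parity class of $\lfloor n/|t|\rfloor$. By Lemma \ref{lem:conc}(a), for some choice every nontrivial correlation is within $O(\sqrt{\eta N\log N})=o(\sqrt N/\log N)$ of $C_{y_\alpha,y_\beta}(t)$. Now use \eqref{eq:fG} and $v'\le(1+\eta)^2v$.
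\end{proof}

\subsection{Attaining the Levenshtein bound}
For aperiodic correlation, it is enough to take arithmetic progressions with distinct prime differences as the sparse sets.

\begin{proof}[Proof of Theorem \ref{thm:lev}]
Let $p_1,\dots,p_M$ be the primes between $(1-3\eta)\sqrt N$ and $(1-\eta)\sqrt N$. Then $M\ge\sqrt N/\log^5N$. Put $v=\lfloor(1-3\eta)\sqrt N\rfloor$ and let $a$ be a pulse on $T=[0,v)$. Define $b_\alpha(p_\alpha j)=a(j)$, and let $b_\alpha$ vanish off the multiples of $p_\alpha$. Take the diagonal array $Z_{\alpha\alpha}=v'\one_{\{0\}}-C_{b_\alpha,b_\alpha}$, which is positive because $|\wh b_\alpha|^2\le v'$. We have $v\le p_\alpha$, $p_\alpha v\le(1-\eta)N$ and $Z_{\alpha\alpha}(0)=\eta^4v$, so Proposition \ref{prop:transfer} applies.

For $\alpha=\beta$, the function $C_{b_\alpha,b_\alpha}+Z_{\alpha\alpha}$ vanishes away from $0$. For $\alpha\ne\beta$, the equation $p_\beta j'-p_\alpha j=t$ has at most one solution with $0\le j,j'<v$, so $|C_{b_\alpha,b_\beta}|\le1$. Hence $\Cap(\mS)\le v+\sqrt N/\log N$.
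\end{proof}

\subsection{Families of polynomial size}\label{sub:sets}
The sets used from now on have a few highly repeated differences. The next proposition shows that these can be ignored.

\begin{prop}\label{prop:marks}
Let $T\subseteq[0,\eta N]$ be the support of a pulse, with $v=|T|\le\sqrt N$. Let $D_1,\dots,D_K\subseteq[0,N)$ be such that each $D_i+T$ is direct and has at least $(1-O(\eta))N$ elements. Let $\mE_i\subseteq D_i\times D_i$ be symmetric and contain the diagonal. Let $r_{ij}(t)$ count the pairs $(x,x')\in D_i\times D_j$ with $x'-x=t$, omitting those in $\mE_i$ when $i=j$. Suppose that $m\ge1$ is an integer with $Km\le N^k$ and $m^2|\mE_i|\le\eta^{10}N$ for all $i$.

Then we can attach $m$ binary sequences of length $N$ to each $D_i$ so that, in all nontrivial cases,
\[|C_{\bs,\bs'}(t)|\le\big(r_{ij}(t)+1/\log N\big)\sqrt N\]
whenever $\bs$ is attached to $D_i$ and $\bs'$ is attached to $D_j$.
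\end{prop}
\begin{proof}
Delete the elements $x\ge(1-2\eta)N$ from each $D_i$. Their translates $x+T$ lie in an interval of length $3\eta N$, so the hypotheses persist, and now $D_i+T\subseteq[0,(1-\eta)N)$.

Fix $i$. Take $m$ functions $b_\alpha$ with independent uniform signs on $D_i$, and put
\[X_{\alpha\beta}(t)=\sum_{(x,x')\in\mE_i,\ x'-x=t}b_\alpha(x)b_\beta(x').\]
The Hermitian matrix $\wh X(\omega)$ has mean $|D_i|I$, and its entries have variance at most $2|\mE_i|$. By Lemma \ref{lem:conc}(b), we can fix the signs so that, for all $\omega$, we have $|\wh b_\alpha(\omega)|^2=O(|D_i|\log^2N)$ and
\[\big\|\wh X(\omega)-|D_i|I\big\|_{\mathrm{op}}=O\big(m\sqrt{|\mE_i|}\log N\big)\le\eta^4\sqrt N.\]
Thus $(|D_i|+\eta^4\sqrt N)\one_{\{0\}}I-X$ is a positive array, whose diagonal entries equal $\eta^4\sqrt N$ at $t=0$. Let $Z$ be the block diagonal array with these $K$ blocks. In every nontrivial case, adding $Z_{\alpha\beta}$ to $C_{b_\alpha,b_\beta}$ removes exactly the pairs omitted from $r_{ij}$. The result follows from Proposition \ref{prop:transfer}.
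\end{proof}

Fix $\lambda\ge1$. For a prime $p>\lambda$, let $\mathcal P_p$ be the set of the $p^{\lambda-1}$ monic polynomials of degree $\lambda$ in $\F_p[X]$ with no term in $X^{\lambda-1}$. Fix a primitive root $g$ modulo $p$. For $f\in\mathcal P_p$, put
\[R_p(f)=\{x\in\Z/p(p-1)\Z: f(x)\equiv g^x\pmod p\}.\]

\begin{lemma}\label{lem:R}
The elements of $R_p(f)$ are distinct modulo $p$, and $p-\lambda\le|R_p(f)|\le p$. Unless $f=\tilde f$ and $t=0$, there are at most $\lambda$ pairs $(x,x')\in R_p(f)\times R_p(\tilde f)$ with $x'-x=t$. If $\lambda=1$ and $t$ is divisible by neither $p$ nor $p-1$, then there is exactly one.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem, each residue modulo $p$ that is not a root of $f$ lifts to exactly one element of $R_p(f)$. A pair with difference $t$ gives a root of $\tilde f(X+t)-g^tf(X)$ in $\F_p$. If this polynomial is zero, then its top two coefficients give $g^t=1$ and $p\mid\lambda t$, so $t=0$ and $f=\tilde f$. In the last case of the lemma, $f=\tilde f=X$, and the nonzero root $t/(g^t-1)$ gives a pair.
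\end{proof}

We combine two such sets so that the translates of a short progression nearly tile an interval.

\begin{lemma}\label{lem:tile}
Let $q>\lambda$ and $p>q+1$ be primes. Put $N^*=p(p-1)q(q-1)$, $v^*=(q-1)(p-q-1)$ and $T^*=p\cdot[0,v^*)\subseteq[0,N^*/q]$. There are $q^{\lambda-1}$ sets $D_i\subseteq[0,N^*)$ and symmetric sets $\mE_i\subseteq D_i\times D_i$ containing the diagonal such that:
\begin{itemize}
\item[(i)] $(p-\lambda)(q-\lambda)\le|D_i|\le pq$, the sum $D_i+T^*$ is direct, and $|\mE_i|\le2p^2q$;
\item[(ii)] each residue modulo $N^*$ is the difference of at most $\lambda^2$ pairs in $D_i\times D_j$, where $\mE_i$ is omitted if $i=j$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $Q=q(q-1)$. Enumerate $\mathcal P_q$ as $(f_i)$ and choose distinct $F_i\in\mathcal P_p$. For a given $i$, list $R_q(f_i)$ as $y_0,y_1,\dots$. Since $\gcd(p,Q)=1$, there are integers $z_r$ with
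\[z_r\equiv y_r\pmod Q,\qquad z_r\equiv0\pmod p,\qquad0\le z_r-rN^*/q<pQ.\]
Let $D_i$ consist of the residues of $Qx+z_r$ modulo $N^*$, where $x\in R_p(F_i)$. Let $\mE_i$ consist of the pairs with the same $x$ or the same $r$.

Two of these elements that are congruent modulo $p$ have the same $x$. If their indices $r$ differ, then their distance modulo $N^*$ exceeds $N^*/q-pQ=pv^*$. This proves (i). For (ii), the difference modulo $Q$ leaves at most $\lambda$ choices of $(r,r')$ by Lemma \ref{lem:R}. Each choice determines $x'-x$ modulo $p(p-1)$, which leaves at most $\lambda$ choices of $(x,x')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $\lambda=4k+2$. Choose a prime $q\sim\eta^{1/2}N^{1/4}$, and let $p$ be the largest prime with $N^*\le N$. Then $p\sim q/\eta$ and $N^*\ge(1-\eta)N$. Lemma \ref{lem:tile} gives $q^{\lambda-1}\ge N^k$ sets with $|D_i|v^*\ge(1-O(\eta))N$ and $|\mE_i|=O(N/q)$. Also $v^*\le\sqrt N$. Apply Proposition \ref{prop:marks} to $N^k$ of these sets, with $T=T^*$ and $m=1$. Since $r_{ij}(t)\le\lambda^2$, the theorem follows.
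\end{proof}

\subsection{Attaining the Welch bound}
For periodic correlation, we need a set in which $t$ and $t-N$ are rarely both differences. We build it digit by digit, modulo a number close to $N$. When two nearby integers are written as differences of such digit strings, their carries almost always come to agree.

By Lemma \ref{lem:R}, $R_q(X)$ is a Sidon set modulo $Q=q(q-1)$. This means that each nonzero residue is the difference of at most one pair.

\begin{lemma}\label{lem:sync}
For every large prime $q$, some translate $B\subseteq[0,Q)$ of $R_q(X)$ modulo $Q$ has the following property. For at least $Q/7$ integers $u$, each of $u-1,u,u+1$ is a positive element of the set $B-B\subseteq\Z$.
\end{lemma}
\begin{proof}
All but $O(q)$ integers $u\in[1,Q/4]$ are differences of $R_q(X)$ modulo $Q$. After a uniformly random translation, such a $u$ fails to lie in $B-B$ with probability $u/Q$. So, for some translate, at most $Q/32+O(q)$ integers in $[1,Q/4]$ are missing from $B-B$. This leaves at least $Q/4-3Q/32-O(q)\ge Q/7$ suitable values.
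\end{proof}

We call these values of $u$ \emph{synchronizing}.

\begin{proof}[Proof of Theorem \ref{thm:welch}]
Choose primes $q\sim\exp\sqrt{\log N}$ and $p\sim q/\eta$. Let $D^*$, $\mE^*$, $T^*$ and $N^*$ come from Lemma \ref{lem:tile} with $\lambda=1$, and let $B$ come from Lemma \ref{lem:sync}. Put $n=\lfloor\sqrt{\log N}/20\rfloor$ and $W=Q^nN^*\le N^{1/7}$. With $z=\sqrt{N/W}\ge N^{3/7}$, choose a prime $p_0\in[z-z^{3/5},z]$. Put $Q_0=p_0(p_0-1)$ and $B_0=R_{p_0}(X)\subseteq[0,Q_0)$. Then $N'=Q_0W$ satisfies
\begin{equation}\label{eq:close}
0\le N-N'\le3Wz^{8/5}\le Q_0.
\end{equation}
Write $W_i=Q_0Q^{i-1}$ for $1\le i\le n+1$, and define
\begin{align*}
D&=B_0+\sum_{i=1}^nW_iB+W_{n+1}D^*\subseteq[0,N'),\\
T&=p_0\cdot[0,p_0-1)+\sum_{i=1}^nW_iq\cdot[0,q-1)+W_{n+1}T^*.
\end{align*}
The sums in $B_0+p_0\cdot[0,p_0-1)$ are distinct modulo $Q_0$, and those in $B+q\cdot[0,q-1)$ are distinct modulo $Q$. Reading from the lowest digit upwards, we see that the sums defining $D$, $T$ and $D+T$ are direct. Hence $T$ is the support of a pulse. Moreover, $T\subseteq[0,\eta N]$, $|T|\le\sqrt N$ and $|D||T|\ge(1-O(\eta))N$.

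Call a pair in $D\times D$ \emph{degenerate} if its members agree in one of the digits $0,\dots,n$, or if their top digits form a pair in $\mE^*$. There are $O(nN/q)$ degenerate pairs. Reading from the lowest digit again shows that a nondegenerate pair is determined by its difference.

Call $t\in(0,N)$ \emph{ambiguous} if $t=x'-x$ and $t-N=y'-y$ for nondegenerate pairs $(x,x')$ and $(y,y')$. We claim that there are at most $2(6/7)^nN$ ambiguous values. For such a $t$, put $\tilde t=y'-y+N'$. By \eqref{eq:close}, $t-Q_0\le\tilde t\le t$. For $1\le i\le n+1$, let
\[t_i=\Big\lfloor\frac{x'}{W_i}\Big\rfloor-\Big\lfloor\frac x{W_i}\Big\rfloor,\qquad\tilde t_i=\Big\lfloor\frac{y'}{W_i}\Big\rfloor-\Big\lfloor\frac y{W_i}\Big\rfloor+\frac{N'}{W_i},\qquad u_i=\Big\lfloor\frac t{W_i}\Big\rfloor.\]
Since $|t_i-t/W_i|<1$ and $|\tilde t_i-\tilde t/W_i|<1$, both $t_i$ and $\tilde t_i$ lie in $\{u_i-1,u_i,u_i+1\}$. For $i\le n$ we have
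\[t_{i+1}=\frac{t_i-\Delta(t_i)}Q,\qquad\tilde t_{i+1}=\frac{\tilde t_i-\Delta(\tilde t_i)}Q,\]
where $\Delta(u)$ is the unique element of $B-B$ congruent to $u$ modulo $Q$.

Suppose that $u_i\bmod Q$ is synchronizing for some $i\le n$. Then $t_{i+1}=\tilde t_{i+1}=\lfloor u_i/Q\rfloor$, and the recursion gives $t_{n+1}=\tilde t_{n+1}$. Thus two pairs of elements of $D^*$, both outside $\mE^*$, have differences that differ by exactly $N^*$. This contradicts Lemma \ref{lem:tile}(ii). So none of the $n$ lowest base-$Q$ digits of $\lfloor t/Q_0\rfloor$ is synchronizing. This condition on $t$ has period $W_{n+1}\le N$ and density at most $(6/7)^n$, which proves the claim.

Let $\mE$ consist of the degenerate pairs and the pairs for which $|x'-x|$ is ambiguous. Then $|\mE|\le N\exp(-3c\sqrt{\log N})$ for an absolute constant $c>0$. Apply Proposition \ref{prop:marks} with $K=1$ and $m=\lceil\exp(c\sqrt{\log N})\rceil$. By construction, $r_{11}(t)+r_{11}(t-N)\le1$ for $0\le t<N$. Therefore, in every nontrivial case,
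\[|C_{\bs,\bs'}(t)|+|C_{\bs,\bs'}(t-N)|\le(1+2/\log N)\sqrt N.\]
This bounds all three kinds of correlation.
\end{proof}

\section{Concluding remarks}\label{sec:5}
Our results are asymptotic existence theorems. The constructions use random signs, and the thresholds for $N$ are far too large for numerical examples. At the lengths where they exist, the explicit families of \cite{Go,JMX1,JMX2} have much better periodic constants than Theorem \ref{thm:poly}. We do not know whether the factor $k^2$ in that theorem can be reduced to $k$, or whether Theorem \ref{thm:welch} holds with a family of size $N^c$.

\end{document}
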